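# Entropic matroids need not be multilinear and are not closed under duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a matroid that has an exact entropic representation, but whose dual is not even a limit of entropy functions. In particular, an entropic matroid need not be multilinear, which answers a 1998 question of Simonis and Ashikhmin. In secret sharing, we obtain an ideal access structure whose dual has optimal information ratio greater than 1. Thus duality preserves neither ideality nor the optimal information ratio. The main new tool is an exact truncation theorem for random variables that are only locally matroidal.

## 1. Introduction

A matroid $M=(E,r_M)$ is *$q$-entropic* if there are random variables $(X_e)_{e\in E}$ on a $q$-element alphabet with $H(X_S)=r_M(S)\log q$ for all $S\subseteq E$. It is *entropic* if this holds for some $q\ge2$. Entropic matroids are the matroids of almost affine codes [18], partition representations [17] and ideal secret sharing schemes [4].

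A matroid is *multilinear*, or *folded-representable*, if a positive multiple of its rank function is the rank function of a subspace arrangement. A polymatroid is *almost entropic* if it is a limit of multiples of entropy functions. Multilinear matroids are entropic, and entropic matroids are almost entropic.

For an access structure $\mathcal A$, let $\sigma(\mathcal A)$ be the infimum, over perfect schemes, of the largest share entropy divided by the secret entropy. Let $\sigma_{\rm lin}(\mathcal A)$ be the same infimum over multilinear schemes. The dual $\mathcal A^*$ consists of the complements of the unqualified sets of $\mathcal A$.

We answer three long-standing questions.

1. Is every entropic matroid multilinear? Equivalently, does every ideal access structure have an ideal multilinear scheme? This was asked by Simonis and Ashikhmin [18], and is recorded as open in [1, 13].
2. Is the dual of an entropic matroid entropic? Equivalently, is the dual of an ideal access structure ideal? See [7, Conjecture 2].
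3. Is $\sigma(\mathcal A)=\sigma(\mathcal A^*)$ for every $\mathcal A$? See [7, Conjecture 1].

**Previous results.** The first question has a positive answer for alphabets of size at most six. The cases $q=2,3$ are due to Beimel and Chor [3]. Beimel, Ben-Efraim, Farràs and Moya [2] settled $q=4,6$. Kalantari and Khazaei settled $q=4$ independently [12], and then $q=5$ [13].

On duality, Kaced [11] proved that almost entropic polymatroids are not closed under duality. Csirmaz [7] deduced a counterexample for schemes that allow small errors, and left the perfect case open. Larson and Le [15] recently showed that duals of algebraic matroids need not be algebraic. Neither almost entropic nor algebraic matroids need be entropic, so these results do not settle the questions above.

**New results.** All three answers are negative.

**Theorem 1.** *For every sufficiently large prime $p$ there is a matroid $M$ of rank $1539$ that is $q$-entropic for some power $q$ of $p$, and whose dual $M^*$ is not almost entropic.*

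**Corollary 2.**

(a) *There is an entropic matroid that is not multilinear over any field.*

(b) *There is an ideal access structure $\mathcal A$ with $\sigma(\mathcal A^*)>1$ and $\sigma_{\rm lin}(\mathcal A)>1$.*

We have not optimized the rank or size. The alphabet is a large prime power, and the question of [13] about prime alphabets remains open.

**Outline.** We build random variables that perform arbitrary computations on hidden values. Each hidden value is spread around a long cycle of a graph, so that small sets of variables have integer entropy (Sections 5 and 6). The truncation theorem of Section 3 turns this local property into an exact representation of a matroid $M$.

If $M^*$ were almost entropic, the truncation could be undone (Section 4). We could then remove the masks and recover the hidden computations inside the dual of an almost entropic polymatroid (Section 7). This contradicts an information inequality, by the phenomenon Kaced discovered.

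The masking is inspired by private circuits [9], and the chaining in Section 3 by universal polar codes [8]. Group-labelled graphs were used to study entropic matroids in [14]. Lemma 5 uses ideas from [5, 6].

## 2. Notation and quoted results

Write $[m]=\{1,\dots,m\}$. For a polymatroid $f$, put
$$f(U\mid V)=f(U\cup V)-f(V),\qquad f(U;V\mid W)=f(U\mid W)-f(U\mid V\cup W).$$
Write $U\preceq V$ if $f(U\mid V)=0$, and $U\equiv V$ if also $V\preceq U$. A set $Z$ is *closed* if it contains every element $e\preceq Z$. Two random variables are *equivalent* if each is a function of the other.

We use the following known facts.

**(F1)** Almost entropic polymatroids form a closed convex cone. The class is closed under restriction, direct sums and contraction $f\mapsto f(\cdot\mid W)$. See [1, §2].

**(F2)** The MMRV inequality [16]: for subsets $S_1,\dots,S_5$ of an almost entropic polymatroid, abbreviated by their indices,
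$$f(1;2\mid3)+f(1;2\mid4)+f(3;4)-f(1;2)+f(1;2\mid5)+f(1;5\mid2)+f(2;5\mid1)\ge0.$$

**(F3)** The Ahlswede–Körner lemma, as stated in [1, §3.2]: for subsets $U,V,W$ of an almost entropic polymatroid, there is an almost entropic extension by an element $Z\preceq U\cup V$ such that $f(S\mid Z)=f(S\mid W)$ for $S=U,\ V,\ U\cup V$.

**(F4)** If a polymatroid realizes a port of a connected matroid and all its singletons have rank 1, then it equals that matroid. This is the Blakley–Kabatianski form of the Brickell–Davenport theorem; see [7, §3].

**(F5)** The dual of a multilinear matroid is multilinear, and $\sigma_{\rm lin}(\mathcal A)=\sigma_{\rm lin}(\mathcal A^*)$. See [10, 7].

From now on, when variables take values in a common alphabet, entropy is taken to the base of the alphabet size. We write $H(S)$ for $H(X_S)$.

## 3. Exact truncation

**Theorem 3.** *Let $|Q|=q\ge2$. Give $\Omega=Q^r$ the uniform distribution, and let $b_1,\dots,b_r$ be its coordinates. Let $X_e:\Omega\to Q$, $e\in E$, be finitely many functions, and let $k$ be an integer with $1\le k\le H(E)$. Suppose that*
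$$H(X_S,b_1,\dots,b_t)\in\mathbb Z\qquad\text{whenever }|S|\le2k,\ 0\le t\le r.\tag{1}$$
*Then $\min(H,k)$ is the rank function of a matroid $M$. Moreover, for some $N$ there is $\Theta\subseteq\Omega^N$ of size $q^{Nk}$ such that the $X_e$, applied coordinatewise to a uniform point of $\Theta$, form a $q^N$-entropic representation of $M$.*

*Proof.* Call $I$ independent if $H(I)=|I|$. If a maximal independent subset of $S$ has fewer than $k$ elements, then by (1) it determines $S$. So the polymatroid $\min(H,k)$ is integer-valued, and is a matroid.

Put $a=r-k$. Each basis partitions $\Omega$ into fibres of size $q^a$. Choose bases $I_1,\dots,I_m$, one for each partition that occurs. Write $\pi_i$ for $X_{I_i}$, applied coordinatewise on powers of $\Omega$.

It suffices to find $\Theta$ meeting every fibre of every $\pi_i$ exactly once. Every basis is then uniform on $\Theta$, and all functional dependencies persist. This is trivial if $m=1$, so assume $m\ge2$, and hence $a\ge1$.

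Make $Q$ an abelian group. We construct $\Psi:\Omega^N\to Q^{aN}$ such that every $(\pi_i,\Psi)$ is injective. Then $\Psi$ is bijective on each fibre, and $\Theta=\Psi^{-1}(0)$ works.

For $|S|\le2k$, let
$$B(S)=\{b_t: H(b_t\mid X_S,b_1,\dots,b_{t-1})=1\}.$$
By (1), these conditional entropies are all 0 or 1. Therefore $(X_S,B(S))$ is injective and $|B(S)|=r-H(S)$. Also, $B(S)$ shrinks as $S$ grows.

*Step 1.* Fix $j\in[m]$. We construct on $\Omega^a$ a map $g_j^j$ to $Q^{a^2-1}$ and, for each $i\ne j$, maps $g_i^j$ to $Q^{a^2}$ and $\mu_i^j$ to $Q$, such that:

- $(\pi_i,g_i^j)$ is injective;
- $g_i^j$ is a function of $(\pi_j,g_j^j)$;
- $\mu_i^j$ is a function of $\pi_i$, and $(\pi_j,g_j^j,\mu_i^j)$ is injective.

Write $B(I_j)=\{t_1,\dots,t_a\}$. Let $g_j^j(\omega_1,\dots,\omega_a)$ list the values $t_u(\omega_s)$ for $u\ne s$, and the differences $t_s(\omega_s)-t_1(\omega_1)$ for $s>1$.

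For $i\ne j$ the partitions differ, so some $e\in I_i$ has $H(I_j+e)=k+1$. Thus $B(I_j+e)=B(I_j)-t_{s_0}$ for some $s_0$. Put $\mu_i^j=X_e(\omega_{s_0})$. Together with $(\pi_j,g_j^j)$, this determines $\omega_{s_0}$ and then every $\omega_s$.

Extend $I_i$ by a set $I'\subseteq I_j$ to a maximal independent subset of $I_i\cup I_j$. The tuple $\gamma=(X_{I'},B(I_i\cup I_j))$ has $a$ entries, and $(\pi_i,\gamma)$ is injective. Moreover, $B(I_i\cup I_j)\subseteq B(I_j)-t_{s_0}$.

Let $g_i^j$ list $\gamma(\omega_1),\dots,\gamma(\omega_a)$, with each entry $t_s(\omega_s)$ replaced by $t_s(\omega_s)-t_{s_0}(\omega_{s_0})$. This is a function of $(\pi_j,g_j^j)$. The tuple $\gamma(\omega_{s_0})$ is unchanged. So from $(\pi_i,g_i^j)$ we recover $\omega_{s_0}$, undo the replacements, and recover everything.

*Step 2.* Let $\Omega'$ be a product of copies of $\Omega^a$, one for each ordered pair $(l,j)$ of distinct indices. The fibres of $\pi_i$ on $\Omega'$ have size $q^D$, where $D=a^2m(m-1)$.

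Let $G_i$ list the values of $g_i^j$ on all copies $(l,j)$. It has $c=D-m+1$ symbols. Put
$$\nu_l=\sum_{j\ne l}\mu_l^j(\text{copy }(l,j)).$$
Then:

(a) $(\pi_i,G_i)$ determines every $G_l$;

(b) $\pi_i$ determines $\nu_i$;

(c) $(\pi_i,G_i,\nu_1,\dots,\nu_m)$ is injective.

Properties (a) and (b) follow directly from Step 1. For (c), the pair $(\pi_i,G_i)$ determines every copy $(l,j)$ with $j\ne i$. Hence $\nu_l$ reveals $\mu_l^i$ on the copy $(l,i)$, which determines that copy too.

*Step 3.* Choose $L\ge2$ so large that $P=c\,(L^m-(L-1)^m)\le L^m$. Take points $\omega_v\in\Omega'$ indexed by $v\in[L]^m$, and mark $P$ of the indices. Let $\delta_i$ be the $i$th unit vector.

Let $s_i$ list the $G_i(\omega_v)$ with $v\notin[L-1]^m+\delta_i$. It has $P$ symbols, which we label $s_{i,v}$ by the marked indices. Let $\Psi$ list:

- $\sum_l G_l(\omega_{u+\delta_l})$, for $u\in[L-1]^m$;
- $\nu_l(\omega_v)+s_{l,v}$, for marked $v$ and all $l$;
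- $\nu_l(\omega_v)-\nu_1(\omega_v)$, for unmarked $v$ and $l>1$.

The number of symbols is $c(L-1)^m+(m-1)L^m+P=DL^m$, as required.

Suppose we know $\pi_i$ and $\Psi$. By (b) we obtain $s_i$. We then obtain every $G_i(\omega_v)$ by induction on $v_i$. Either it is listed in $s_i$, or $v=u+\delta_i$ with $u\in[L-1]^m$. In the second case, the other terms of the sum indexed by $u$ belong to indices with $i$th coordinate $v_i-1$, so they are known by induction and (a).

By (a) we now know every $s_l$. With (b), this gives every $\nu_l(\omega_v)$. By (c) we know every $\omega_v$. ∎

## 4. Two lemmas about duals

For subsets $S_1,\dots,S_5$ of a polymatroid, define
$$\begin{aligned}\Delta_f={}&f(1;2\mid45)+f(1;2\mid35)+f(3;4\mid125)-f(1;2\mid345)\\&+f(1;2\mid34)+f(1;5\mid34)+f(2;5\mid34).\end{aligned}$$
This is the expression in (F2) with each conditioning set complemented.

The first lemma undoes a truncation.

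**Lemma 4.** *Let $M$ be a matroid on $E$ with $M^*$ almost entropic, and let $B\subseteq E$. For each $e\notin B$, let $D_e\subseteq B$ span $e$ in $M$. For $T\subseteq E\setminus B$, put $D_T=\bigcup_{e\in T}D_e$ and $C_T=T\cup D_T$. Suppose that $D_T$ is independent whenever $|T|\le6$. Then there is a polymatroid $\rho$ on $E$ such that:*

(a) *$\rho(e)\le1$ for all $e$, and $\rho(E)=|B|$;*

(b) *$\rho=r_M$ on the subsets of $C_T$ whenever $|T|\le6$;*

(c) *$\Delta_{\rho(\cdot\mid J)}(S_1,\dots,S_5)\ge0$ for all pairwise disjoint $J,S_1,\dots,S_5$.*

*Proof.* Let $f=r_{M^*}$. In an almost entropic extension of $f$ we construct sets $Y_T\preceq E$, for all $T\subseteq E\setminus B$, such that:

1. $f(Y_T)=f(E)-|T|$;
2. $Y_T\preceq Y_{T'}$ for $T'\subseteq T$;
3. $e\preceq Y_T$ for $e\in E\setminus(B\cup T)$;
4. $Y_T\cup T\equiv E$.

These properties imply
$$Y_T\cup(T\setminus T')\equiv Y_{T'}\qquad(T'\subseteq T).\tag{2}$$
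Indeed, the left side is determined by the right side, and has rank at least $f(E)-|T'|$.

For $|T|\le6$, take $Y_T=E\setminus C_T$. The properties hold because $D_T$ is a basis of $C_T$ in $M$.

Now let $|T|>6$, and assume that all proper subsets have been treated. Write $T=\{e_1,e_2,\dots\}$ and $A_i=Y_{T-e_i}$. By property 3 and (2), for every nonempty index set $I$,
$$\bigcup_{i\in I}A_i\equiv Y_{T\setminus\{e_i:\,i\in I\}},\qquad f\Big(\bigcup_{i\in I}A_i\Big)=f(E)-|T|+|I|.$$
In particular, $f(A_1;A_2\mid A_i)=0$ for $i\ge3$.

Apply (F3) to $A_1,A_2,A_3$. It gives $Z\preceq A_1\cup A_2$ with
$$f(A_1\mid Z)=f(A_2\mid Z)=1,\qquad f(A_1\cup A_2\mid Z)=2.$$
Hence $f(Z)=f(E)-|T|$, $Z\preceq A_1$, $Z\preceq A_2$, and $f(A_1;A_2\mid Z)=0$. Put $Y_T=Z$.

Whenever $W\preceq A_1$ and $W\preceq A_2$, submodularity gives $f(W\mid U)\le f(A_1;A_2\mid U)$. Taking $(W,U)=(Z,A_i)$ proves property 2. Taking $(W,U)=(e,Z)$ proves property 3. Finally, $f(e_1\mid Z)\ge f(e_1\mid A_2)=1$ by (2). So $Z+e_1\equiv A_1$, which gives property 4. This completes the construction.

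Let $g=f(\cdot\mid Y_{E\setminus B})$, restricted to $E$. It is almost entropic, with $g(e)\le1$ and $g(E)=|E|-|B|$. Define
$$\rho(S)=|S|-g(E)+g(E\setminus S).$$
This is a polymatroid satisfying (a).

If $S\subseteq C_T$ and $|T|\le6$, then $Y_{E\setminus B}\preceq E\setminus S$. Thus $g(E)-g(E\setminus S)=f(E)-f(E\setminus S)$, proving (b).

For disjoint $U,V,W$ we have $\rho(U;V\mid W)=g(U;V\mid E\setminus(U\cup V\cup W))$. So (c) is (F2) for the contraction of $g$ by $E\setminus(J\cup S_1\cup\dots\cup S_5)$. ∎

The second lemma says that property (c) is incompatible with arbitrary computation. Put $n=1500$, and let $\mathcal F$ be the set of all functions $\mathbb F_p^n\to\mathbb F_p$.

**Lemma 5.** *Let $p$ be sufficiently large. Let $\chi$ be a polymatroid on $\mathcal F$ such that:*

(i) *$\chi(\phi)\le1$ for every $\phi$;*

(ii) *$\chi(\phi\mid S)=0$ whenever $\phi$ is a function of the members of $S$;*

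(iii) *$\chi(\mathcal F)\ge n$.*

*Then $\Delta_\chi(S_1,\dots,S_5)<0$ for some pairwise disjoint sets $S_i$.*

*Proof.* We first give a small instance of Kaced's phenomenon [11], measuring entropy in bits. Let $\xi_1,\xi_2,\xi_5$ be independent uniform bits, put $\xi_2'=\xi_2\oplus\xi_5$, and define
$$\xi_3=\begin{cases}\xi_5&\text{if }\xi_1=\xi_2'=1,\\ *&\text{otherwise,}\end{cases}\qquad
\xi_4=\begin{cases}\xi_5&\text{if }\xi_1=\xi_2'=0,\\ *&\text{otherwise.}\end{cases}$$
Given $(\xi_3,\xi_4)$, the three original bits are either determined or uniform subject to one parity equation. So the last three terms of $\Delta$ vanish. The third term also vanishes.

Given $\xi_5$, the variables $\xi_3$ and $\xi_4$ are equivalent to the minimum and maximum of $\xi_1,\xi_2'$. The first two terms therefore each equal $\frac34\log_23-1$, and the subtracted term equals $\frac12$. The total is $\frac32\log_23-\frac52<-0.12$. Thus $h(U)=H(\xi_U)/3$ satisfies $h([5])=1$ and $\Delta_h<-0.04$.

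Let $W$ be the set of sequences of length $8t$ containing each of the eight values of $\xi$ exactly $t$ times. Take $t$ minimal with $|W|\ge p^n$. By Stirling's formula, the projection of $W$ to the variables in $U\subseteq[5]$ has size $p^{nh(U)+o(1)}$ as $p\to\infty$. By symmetry, its fibres have equal size $p^{n-nh(U)+o(1)}$.

Embed $\mathbb F_p^n$ in $W$. Encode the $i$th projection by a set $S_i$ of at most $n$ functions in $\mathcal F$. Adding constants to these functions makes the five sets disjoint.

For large $p$, the tuple $S_U=\bigcup_{i\in U}S_i$ can be encoded by at most $nh(U)+2$ functions. It becomes injective after adding at most $n-nh(U)+2$ functions. By (i)–(iii),
$$|\chi(S_U)-nh(U)|\le2.$$
The expression $\Delta$ has 28 rank terms, so $\Delta_\chi<-0.04n+56<0$. ∎

## 5. The construction

Fix the absolute constants
$$d=n+3,\qquad k=d+36=1539,\qquad K=15k,\qquad \ell=6dK,$$
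and let $p$ be a sufficiently large prime.

Let $A=\mathbb F_p^d$, with basis $\mathbf e_1,\dots,\mathbf e_d$. Define a commutative multiplication by $\mathbf e_{n+1}\mathbf e_{n+2}=\mathbf e_{n+3}$, with all other products of basis vectors zero. Then $R=\mathbb F_p\oplus A$ is a commutative ring in which $A^3=0$.

The *input* is a uniform vector $x=(x^1,\dots,x^d)\in A^d$. Let $\Lambda$ be the additive group of all maps $A^d\to A$, and let
$$G=\Lambda\rtimes GL(A).$$
An element $g=(f,T)$ acts on $A$-valued variables by $g\cdot y=Ty+f(x)$. We call $T$ its linear part.

Regard members of $\mathcal F$ as functions on $A$ through the first $n$ coordinates. For $\tau=(m,\phi,\psi)\in[d]\times\mathcal F\times\mathcal F$, define three elements of $\Lambda$:
$$f_{\tau1}=\phi(x^m)\mathbf e_{n+1},\qquad f_{\tau2}=\psi(x^m)\mathbf e_{n+2},\qquad f_{\tau3}=f_{\tau1}+f_{\tau2}+f_{\tau1}f_{\tau2}.$$

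### 5.1 A graph with gains in $G$

Build a square complex as follows. The sides of each square are oriented rightward and upward.

- Start with a vertex $o$ and a loop $[g]$ at $o$ for every $g\in G$.
- For all $g,h\in G$, attach a *relation square* with bottom $[g]$, right side $[h]$, left side $[1]$ and top $[hg]$.
- For every $\tau$ and $s\in[3]$, add a new vertex, an edge from $o$ to it, and a loop at it, called a *port*. Attach a square with bottom $[f_{\tau s}]$, top the port, and both vertical sides the new edge. This square is a *tube*.

Call these cells *coarse*. Subdivide each coarse edge into $\ell$ edges and each square into an $\ell\times\ell$ grid of *faces*. Let $\Gamma$ be the resulting oriented graph. An edge has *index* $i$ if it runs from coordinate $i-1$ to coordinate $i$ in its own direction.

Give each edge $e$ a *gain* $\theta(e)\in G$. A reversed edge has the inverse gain, and a path $e_1,\dots,e_t$ has gain $\theta(e_t)\cdots\theta(e_1)$. A *potential* for a set of edges is a map $\kappa$ from vertices to $G$ such that $\theta(uv)=\kappa(v)\kappa(u)^{-1}$ on those edges.

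- On $[g]$, the last edge has gain $g$ and the others have gain $1$.
- In the tube $(\tau,s)$, horizontal edges of index $\ell$ have gain $f_{\tau s}$ and all others have gain $1$.
- The boundary of a relation square has total gain $1$. Choose a potential on the boundary of the unglued square, and extend it arbitrarily to the interior vertices. Use it to define the interior gains.

The gain around every face is then $1$.

**Lemma 6.** *Every set of fewer than $\ell$ edges has a potential $\kappa$ on $\Gamma$ with values in $\{1,g^{-1}\}$ on each loop $[g]$, and in $\{1,f_{\tau s}^{-1}\}$ on each tube $(\tau,s)$.*

*Proof.* The set misses some index $c$. Delete all edges of index $c$ and the faces containing them. In each coarse cell, slide coordinates in $[0,c-1]$ to $0$, and coordinates in $[c,\ell]$ to $\ell$. This respects the gluings and contracts each remaining component to a single coarse vertex.

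Every remaining closed walk therefore has gain $1$. Let $\kappa(v)$ be the gain of a remaining path from a coarse vertex to $v$. Choosing this path within the loop or tube gives the stated values. ∎

The loop $[g]$ is *anchored* if $g\in GL(A)$, if $g\in\Lambda$ is constant, or if $g$ is one of the maps $x^m\in\Lambda$. Its vertices are also called anchored. The *collar* of a tube consists of its vertices at height at least $\ell/2$. All other vertices are *free*.

Each collar is at distance at least $\ell/2$ from the other collars and from the anchored vertices.

### 5.2 The variables

Let $V$ consist of the vertices of $\Gamma$ and, for each $\tau$, a set of $\ell(\ell-1)+1$ *inner indices*. Let $V_\tau$ consist of the three collars and the inner indices of $\tau$.

Take *masks* $\zeta_v\in A$ for $v\in V$, and further variables $\eta_v\in A$ for the free vertices. All of these are uniform, and independent of each other and of $x$. We also use scalars $\bar y_v,\lambda_v\in\mathbb F_p$ for $v\in V_\tau$, which are chosen in Lemma 7.

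The ground set $E$ has three kinds of elements.

**Sources.** These are $x^1,\dots,x^d$ and the variables $z_v=\zeta_v-F_v$ for $v\in V$, where
$$F_v=\begin{cases}0&v\text{ anchored},\\ \lambda_vx^m&v\in V_\tau,\ \tau=(m,\phi,\psi),\\ \eta_v&v\text{ free}.\end{cases}$$
Let $B$ be the set of sources.

**Edges.** For an edge $e=uv$ of $\Gamma$, put
$$X_e=\zeta_v-\theta(e)\cdot\zeta_u.$$
Given a potential $\kappa$, write $T_v$ for the linear part of $\kappa(v)$. Put $\tilde\zeta_v=\kappa(v)^{-1}\cdot\zeta_v$ and $\tilde F_v=\kappa(v)^{-1}\cdot F_v$. On the edges covered by the potential,
$$X_{uv}=T_v(\tilde\zeta_v-\tilde\zeta_u),\qquad z_v=T_v(\tilde\zeta_v-\tilde F_v).\tag{3}$$
In particular, each edge of a face is a function of the other three.

**Inner elements.** Fix $\tau$. Put $\alpha=1+f_{\tau1}$ and $\beta=1+f_{\tau2}$, so that $\alpha\beta=1+f_{\tau3}$ in $R$. For $v\in V_\tau$, put $y_v=\bar y_v+\zeta_v\in R$.

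Denote the $y_v$ along the three ports by $s_i,t_i,w_i$, respectively, for $0\le i<\ell$. Denote those at inner indices by $h_*$ and $h_{ij}$, for $i\in\mathbb Z/\ell$ and $1\le j<\ell$. Extend this notation by
$$s_\ell=s_0-\alpha,\quad t_\ell=t_0-\beta,\quad w_\ell=w_0-\alpha\beta,\quad h_{i0}=h_*,\quad h_{i\ell}=w_i-\beta s_i.$$
The last formula gives the same value for $i=0$ and $i=\ell$. Define
$$\begin{aligned}a_i&=s_i-s_{i-1},& b_j&=t_j-t_{j-1},\\ W_{ij}&=h_{ij}-h_{i-1,j}+a_i(t_0-t_j),\qquad& U_{ij}&=h_{ij}-h_{i,j-1}.\end{aligned}$$
The inner elements are the $W_{ij}$ with $i\in[\ell]$, $j\in[\ell-1]$, and the $U_{ij}$ with $i\in\mathbb Z/\ell$, $j\in[\ell]$. Each takes values in a fixed coset of $A$, which we identify with $A$.

We have $W_{i0}=0$ and $W_{i\ell}=w_i-w_{i-1}$. Up to additive constants, $a_i$, $b_i$ and $W_{i\ell}$ are the edges of index $i$ on the three ports. For $i,j\in[\ell]$,
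$$W_{ij}-W_{i,j-1}=U_{ij}-U_{i-1,j}-a_ib_j.\tag{4}$$

The *support* of an element is the set of indices of the masks in its defining formula. Every support has size at most six.

## 6. An entropic matroid

### 6.1 Multiplication is locally matroidal

For $\tau=(m,\phi,\psi)$, let $E_\tau$ consist of $x^m$ and all elements with nonempty support contained in $V_\tau$.

**Lemma 7.** *For large $p$, the scalars can be chosen so that the $\lambda_v$, $v\in V_\tau$, are distinct, and every $S\subseteq E_\tau$ with $|S|<\ell$ has integer entropy.*

*Proof.* Call the edges and inner elements of $E_\tau$ *plain*. Up to an additive constant, each is an integer polynomial $P_e(y,\alpha,\beta)$. Also put $P_{z_v}=y_v$. This list of polynomials does not depend on $p$ or $\tau$.

Choose an integer point $\bar y$ at which every subfamily of the $P_e(y,1,1)$ has its maximal Jacobian rank. Take $p$ large enough to preserve these ranks.

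Attach to each element a linear form in $(\zeta,x^m)$ with coefficients in $\mathbb F_p$. For a plain element, take the differential of $P_e(y,1,1)$ at $\bar y$. For $z_v$, take $\zeta_v-\lambda_vx^m$. For $x^m$, take $x^m$. Let $r_1(S)$ be the rank of the forms of $S$. Let $r_0(S)$ be the rank of the *reduced forms*, obtained by setting $x^m=0$.

For each $S$ whose reduced forms have a linear relation involving some $z_v$, fix one such relation. If its coefficients on the $z_v$ are $c_v$, require $\sum c_v\lambda_v\ne0$. These requirements and distinctness exclude a number of hyperplanes bounded independently of $p$, so they can be met. They ensure the following:

$(*)$ If the forms of $S$ do not span $x^m$, then no relation among its reduced forms involves a $z_v$.

We prove three claims.

*Claim A: $H(S)\ge r_1(S)$.*

Each element is a constant, plus its linear form, plus an error. The error is a linear combination of $f_{\tau1}$, $f_{\tau2}$, and products of two terms from among these and the masks.

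The maps $f_{\tau1},f_{\tau2}$ occupy coordinates $n+1,n+2$ and depend only on the first $n$ coordinates of $x^m$. Products occupy coordinate $n+3$ and depend only on earlier coordinates. Thus coordinate $t$ of the error depends only on coordinates before $t$ of the masks and of $x^m$. Revealing coordinates in order shows that elements with independent forms are jointly uniform.

*Claim B: $H(S\mid x^m)\le r_0(S)$.*

Fix $x^m$. Then $z_v$ is equivalent to $y_v$, and $\alpha,\beta$ are fixed units. Divide $y_v$ by $\alpha$ on the first collar, by $\beta$ on the second, and by $\alpha\beta$ on the rest of $V_\tau$. This preserves the uniform distribution on each coset $\bar y_v+A$. In the new variables, each $P_e(y,\alpha,\beta)$ is a unit multiple of $P_e(y,1,1)$. So we may assume $\alpha=\beta=1$.

Choose $S_0\subseteq S$ whose reduced forms are a basis for those of $S$. Complete its polynomials, centred at $\bar y$, to formal coordinates over $\mathbb Q$. The Jacobian rank of $S$ is maximal at $\bar y$, so every polynomial of $S$ has zero derivative in each additional coordinate. It is therefore a rational power series in the centred polynomials of $S_0$.

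Truncate these identities modulo terms of degree three. Over all $S$, only finitely many denominators occur. For large $p$, the truncated identities hold in $R$, because $A^3=0$. Hence $S_0$ determines $S$ once $x^m$ is fixed.

*Claim C: a set of fewer than $\ell$ plain elements is independent of $x^m$.*

Choose $c\in[\ell]$ such that the set contains no edge of index $c$, no $W_{cj}$ and no $U_{ic}$. In the three collars, add $\alpha$, $\beta$ and $\alpha\beta$, respectively, to the $y_v$ with horizontal coordinate in $\{c,\dots,\ell-1\}$. Denote the new variables by primes. On the ports this reads
$$s_i'=s_i+\alpha\mathbf 1_{i\ge c},\qquad t_i'=t_i+\beta\mathbf 1_{i\ge c},\qquad w_i'=w_i+\alpha\beta\mathbf 1_{i\ge c},$$
with equal values at $i=0$ and $i=\ell$. Put $h_{ij}'=h_{ij}+\beta s_i'\mathbf 1_{j\ge c}$. Then $h_{i0}'=h_*$ and $h_{i\ell}'=w_i'$.

Up to a constant, each collar edge of index other than $c$ is a difference of two primed variables. Also,
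$$W_{ij}=h'_{ij}-h'_{i-1,j}+(s_i'-s_{i-1}')(t_0'-t_j')\quad(i\ne c),\qquad U_{ij}=h'_{ij}-h'_{i,j-1}\quad(j\ne c).$$
For each value of $x^m$, the variables $y_v'$, $v\in V_\tau$, are independent and uniform on cosets that do not depend on $x^m$. This proves the claim.

Now let $|S|<\ell$. If its forms span $x^m$, Claim B gives $H(S)\le1+r_0(S)=r_1(S)$. Otherwise, let $S'$ be its plain part. Claims B and C and $(*)$ give
$$H(S)\le|S\setminus S'|+H(S')\le|S\setminus S'|+r_0(S')=r_0(S)=r_1(S).$$
By Claim A, $H(S)=r_1(S)$ in both cases. ∎

### 6.2 Making the $\eta_v$ functions of the input

For a path $P$ from $u$ to $v$ in $\Gamma$ with at most $K$ edges, define its *leak*
$$L_P=F_v-\theta(P)\cdot F_u.$$
Let $\mathcal L$ consist of these leaks and $x^1,\dots,x^d$. Its members are functions of $(x,\eta)$.

**Lemma 8.** *The family $\mathcal L$ satisfies (1) with $d$ in place of $k$, for the coordinates $x^1,\dots,x^d$ followed by the $\eta_v$.*

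*Proof.* Take at most $2d$ members. Their paths have at most $2dK<\ell/2$ edges in total, so Lemma 6 gives a potential for them. Then $L_P=T_v(\tilde F_v-\tilde F_u)$.

Form an auxiliary graph by joining the two ends of each path. Choose a root $v_0$ in each component, non-free if possible. The leaks are jointly equivalent to the differences $\tilde F_v-\tilde F_{v_0}$.

The differences with $v$ free and $v\ne v_0$ are jointly uniform and independent of $x$. If $v\ne v_0$ is not free, the distance bound leaves two cases.

- Both $v$ and $v_0$ are anchored. By Lemma 6, each of $\tilde F_v,\tilde F_{v_0}$ is a constant or some $x^m$.
- Both lie in one collar. The difference is $(\lambda_v-\lambda_{v_0})x^m+\varepsilon f_{\tau s}$ with $\varepsilon\in\{0,\pm1\}$. This is a bijective function of $x^m$, because $f_{\tau s}$ depends on the first $n$ coordinates and occupies the last three.

So the remaining differences, together with any of the $x^m$, are equivalent to a family of $\mathbb F_p$-linear combinations of $x^1,\dots,x^d$. Such a family has integer entropy. This proves (1) for $t\le d$.

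For $t>d$, condition on $x$. The free $\tilde F_v$ are then independent, uniform and equivalent to the corresponding $\eta_v$. All other $\tilde F_v$ are constants. The conditional entropy is the rank of a fixed family of linear forms, so it is an integer. ∎

Apply Theorem 3 to $\mathcal L$ at rank $d$, obtaining $N$ and $\Theta$. The variables $x^1,\dots,x^d$ form a basis, so $x:\Theta\to(A^N)^d$ is a bijection.

**From now on the probability space is $\Theta\times(A^N)^V$, with the uniform distribution.** The second factor supplies the masks. All formulas are applied coordinatewise, and the alphabet is $A^N$. The following hold.

- Every subfamily of $\mathcal L$ has integer entropy.
- The pair $(x,\zeta)$ is still uniform, so Lemma 7 remains valid.
- Every $F_v$ is a function of $x$, so the sources $B$ form a coordinate system.

For $e\notin B$, let $D_e$ consist of $x^1,\dots,x^d$ and the $z_v$ with $v$ in the support of $e$. Then $e$ is a function of $D_e$.

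### 6.3 All small sets have integer entropy

**Lemma 9.** *Every $S\subseteq E$ with $|S|\le K$ has integer entropy.*

*Proof.* Set aside the elements $x^m$ of $S$. Join two remaining elements if their supports meet, and call the components *clusters*. Clusters are independent given $x$.

We show that each cluster $C$ determines a subfamily $\mathcal L_C\subseteq\mathcal L$ such that
$$H(C\mid\mathcal L_C)=H(C\mid x)\in\mathbb Z.\tag{5}$$

Suppose first that some support in $C$ contains an inner index of $\tau$. The supports of inner elements meet $\Gamma$ only on their ports, and $K<\ell/2$, so $C\subseteq E_\tau$. Apply Lemma 7 to $C$ and $C+x^m$. It shows that $C$ either determines $x^m$ or is independent of it. Take $\mathcal L_C=\{x^m\}$ or $\varnothing$, respectively.

Otherwise, $C$ consists of the edges of a connected subgraph of $\Gamma$, possibly a single vertex, and some of the $z_v$ at its vertices. Choose a potential and a spanning tree for this subgraph. By (3), $C$ is equivalent to the following data:

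- the differences $\tilde\zeta_v-\tilde\zeta_u$ along the tree;
- one source $z_{v_0}\in C$, if $C$ contains any;
- the leaks of the tree paths from $v_0$ to the other $v$ with $z_v\in C$.

The first two groups are jointly uniform and independent of $x$. Taking the third group as $\mathcal L_C$ proves (5).

Let $\mathcal L_S$ be the union of the $\mathcal L_C$ and the elements set aside. It is determined by $S$, and also by $x$. Hence
$$\sum_CH(C\mid x)=H(S\mid x)\le H(S\mid\mathcal L_S)\le\sum_CH(C\mid\mathcal L_C).$$
By (5), equality holds throughout. So $H(S)=H(\mathcal L_S)+\sum_CH(C\mid x)$ is an integer. ∎

A set $S$ of at most $2k$ elements is a function of a set $D\subseteq B$ of at most $d+12k$ sources. For every $B'\subseteq B$,
$$H(S\cup B')=H(S\cup(B'\cap D))+|B'\setminus D|.$$
This is an integer by Lemma 9, since $14k+d\le K$. Thus Theorem 3 applies a second time, with coordinates $B$. The function
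$$r_M=\min(H,k)$$
defines a matroid $M$ of rank $1539$ that is $q$-entropic for a power $q$ of $p$.

## 7. The dual is not almost entropic

Suppose that $M^*$ is almost entropic. If $T\subseteq E\setminus B$ and $|T|\le6$, then $|D_T|\le d+36=k$, so $D_T$ is independent in $M$. Let $\rho$ be given by Lemma 4.

By Lemma 4(b), every functional dependency within such a set $C_T$ holds in $\rho$. This includes the dependencies within each $D_e+e$, those around a face, and those given by (4). We use no others.

### 7.1 Removing the masks

Form a spanning tree of $\Gamma$ from two sets of edges:

- all edges lying on coarse edges, except the last edge of each loop or port;
- all interior vertical edges of index less than $\ell$ in each square.

Let $J$ consist of this tree, the source $z_o$, and, for every $\tau$, the element $U_{0\ell}$ and all $U_{ij}$ with $j<\ell$. Then $|J|=|V|=|B|-d$.

The set $J\cup\{x^1,\dots,x^d\}$ spans $E$ in $\rho$. Indeed, following the tree from $o$ gives $z_v$ for every vertex. Next, $U_{0\ell}$ gives the source belonging to $h_{0,\ell-1}$. The other $U_{ij}$ in $J$ then give the sources belonging to $h_*$ and all the inner $h_{ij}$. Finally, $B$ spans $E$. Therefore
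$$\rho(x^1,\dots,x^d\mid J)=\rho(E)-\rho(J)\ge|B|-|J|=d.\tag{6}$$

Let $\epsilon(g)$ be the last edge of the loop $[g]$.

**Lemma 10.** *Let $Z\supseteq J$ be closed in $\rho$, and put $G_Z=\{g:\epsilon(g)\in Z\}$.*

(a) *$G_Z$ contains $GL(A)$ and the constant maps. If the map $x^m$ is in $G_Z$, then the source $x^m$ is in $Z$.*

(b) *$G_Z$ is a subgroup of $G$.*

(c) *If $f_{\tau1},f_{\tau2}\in G_Z$, then $f_{\tau3}\in G_Z$.*

*Proof.* (a) On an anchored loop, $z_v=\zeta_v$. Starting from $z_o$ and following the tree edges puts all its $z_v$ in $Z$. Its last edge is $z_o-g\cdot z_u$, where $u$ precedes $o$. If $g$ is linear or constant, this is a function of $z_o$ and $z_u$. If $g=x^m$, it determines $x^m$ together with $z_o$ and $z_u$.

(b) Consider a coarse square whose vertical sides lie in $Z$. We claim that its top lies in $Z$ if and only if its bottom does.

All its vertical edges of index less than $\ell$ lie in $Z$. So do the top and bottom edges of index less than $\ell$. Apply the face dependencies upward through the first $\ell-1$ columns of faces. This puts all horizontal edges of index less than $\ell$ in $Z$. Applying them along the top row then gives the remaining vertical edges. The last column of faces now proves the claim.

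By (a), $1\in G_Z$. Applying the claim to relation squares shows that $G_Z$ is closed under products. Since $G$ is finite, $G_Z$ is a subgroup.

(c) The vertical sides of tubes lie in $J$. By the claim, the first two ports of $\tau$ lie in $Z$, so all $a_i,b_j$ are in $Z$. Induction on $j$ in (4) gives $W_{ij}\in Z$ for $j<\ell$.

Now use (4) with $j=\ell$. The element $U_{0\ell}$ and the port edges $W_{i\ell}$, $i<\ell$, lie in $J$. We obtain $U_{1\ell},\dots,U_{\ell-1,\ell}$ in turn. Since $U_{\ell\ell}=U_{0\ell}$, the equation with $i=\ell$ gives $W_{\ell\ell}$. Thus the third port lies in $Z$, and its tube gives $f_{\tau3}\in G_Z$. ∎

### 7.2 Recovering arbitrary computation

For any function $\phi:A\to\mathbb F_p$, put
$$\hat\phi=\sum_{m=1}^d\phi(x^m)\mathbf e_m\in\Lambda.$$
Define a polymatroid on these functions by
$$\chi(S)=\rho\big(\{\epsilon(\hat\phi):\phi\in S\}\mid J\big).$$
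We verify that its restriction to $\mathcal F$ satisfies the hypotheses of Lemma 5. Hypothesis (i) follows from $\rho(e)\le1$.

Given $S$, let $Z$ be the closure of $J\cup\{\epsilon(\hat\phi):\phi\in S\}$. By Lemma 10, $G_Z\cap\Lambda$ is an additive group that contains the constants and is invariant under $GL(A)$. Every matrix is a sum of invertible matrices, so it is invariant under all linear maps of $A$. Consequently,
$$\hat\phi\in G_Z\iff\phi(x^m)\mathbf e_t\in G_Z\ \text{ for all }m,t\in[d].\tag{7}$$

The set $\{\phi\in\mathcal F:\hat\phi\in G_Z\}$ contains the constants and is closed under addition. It is also closed under multiplication, by (7), Lemma 10(c), and the identity
$$f_{\tau3}-f_{\tau1}-f_{\tau2}=\phi(x^m)\psi(x^m)\mathbf e_{n+3}.$$
If $S\subseteq\mathcal F$, every function of the members of $S$ is a polynomial in them over $\mathbb F_p$. This proves (ii).

Next, let $S$ consist of the $d$ coordinate functions on $A$. By (7), every map $x^m=\sum_t x^m_t\mathbf e_t$ belongs to $G_Z$. Lemma 10(a) and (6) give $\chi(S)\ge d$. Removing the last three coordinate functions lowers the rank by at most three. Hence $\chi(\mathcal F)\ge n$, which is (iii).

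Lemma 5 now gives pairwise disjoint sets with $\Delta_\chi<0$. But the elements $\epsilon(\hat\phi)$ are distinct and lie outside $J$, so Lemma 4(c) gives $\Delta_\chi\ge0$. This contradiction proves Theorem 1. ∎

## 8. Proof of Corollary 2

If $M$ were multilinear, then $M^*$ would be multilinear by (F5), and hence almost entropic. This proves (a).

By (F1), some connected component $M_0$ of $M$ has a dual that is not almost entropic. This component is entropic and has at least two elements. Let $\mathcal A$ be one of its ports. Then $\mathcal A$ is ideal, and $\mathcal A^*$ is the corresponding port of $M_0^*$.

Every participant in a port of a connected matroid is essential, so every share has at least the entropy of the secret. Suppose that $\sigma(\mathcal A^*)=1$. Take schemes with ratios tending to 1, and normalize their entropy functions so that the secret has rank 1. A subsequence converges to an almost entropic polymatroid that realizes $\mathcal A^*$ and has all singleton ranks equal to 1. By (F4) it is $M_0^*$, a contradiction.

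Hence $\sigma(\mathcal A^*)>1$. By (F5),
$$\sigma_{\rm lin}(\mathcal A)=\sigma_{\rm lin}(\mathcal A^*)\ge\sigma(\mathcal A^*)>1=\sigma(\mathcal A).\qquad∎$$
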